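# Rigidity of Roe coronas in ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify uniform Roe coronas of uniformly locally finite metric spaces, with no set-theoretic or geometric hypothesis. Two such coronas are isomorphic if and only if the boundary coarse groupoids of the spaces are isomorphic. It follows in ZFC that the uniform Roe corona of a finitely generated group determines the group up to bi-Lipschitz equivalence, and that its Roe corona determines it up to quasi-isometry. Earlier corona rigidity theorems required forcing axioms. The proof adapts the random-sign concentration argument of Martínez and Vigolo to algebras without minimal projections.

## 1. Introduction

A *space* means an infinite, uniformly locally finite metric space. The uniform Roe algebra $C_u^*(X)$ is the closure of the finite-propagation operators on $\ell^2(X)$. The Roe algebra $C^*(X)$ is the closure of the locally compact finite-propagation operators on $\ell^2(X;\ell^2)$. Their quotients by the compact operators are the *uniform Roe corona* $Q_u^*(X)$ and the *Roe corona* $Q^*(X)$. Isomorphisms of C\*-algebras are \*-isomorphisms.

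### Previous results

Rigidity of the algebras themselves, first studied by Špakula and Willett [SW], is now understood. An isomorphism of uniform Roe algebras gives a coarse equivalence [B+], and even a bijective one, by Vignati [V]. Zhang [Z] extended this to non-metrizable coarse spaces. Martínez and Vigolo [MV] proved that an isomorphism of Roe algebras gives a coarse equivalence. These proofs use the compact operators to implement the isomorphism by a unitary.

Braga, Farah and Vignati asked whether $Q_u^*(X)\cong Q_u^*(Y)$ implies coarse equivalence [BFV, Problem 1.3]. The best results known to us are the following.

* Under the forcing axioms $\mathrm{OCA_T}+\mathrm{MA}_{\aleph_1}$ the answer is yes ([BFV] and [B+, Theorem 1.5]).
* Under the same axioms, and if $X$ has property A, cofinite subsets of $X$ and $Y$ are bijectively coarsely equivalent [BFV, Corollary 1.10].
* Under the Continuum Hypothesis the answer is no, by Brian and Farah [BrF, Theorem B].
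* In ZFC, the centre of $Q_u^*(X)$ recovers the Higson corona [B++, Proposition 3.6]. The known rigidity theorem for Higson coronas again uses forcing axioms [V2].

This leaves open what the corona remembers in ZFC, and in particular whether rigidity holds in ZFC for groups. We settle both questions.

### New results

Write $\partial X=\beta X\setminus X$. Its clopen subsets are the sets $\partial S$ with $S\subseteq X$. A *partial translation* is an injection $t:S\to X$ with $\sup_x d(x,t(x))<\infty$. It induces a homeomorphism $\partial S\to\partial(tS)$. Let $\Gamma_X$ be the set of these partial homeomorphisms.

A *boundary isomorphism* from $X$ to $Y$ is a homeomorphism $h:\partial X\to\partial Y$ with $h\Gamma_Xh^{-1}=\Gamma_Y$. This is the same as an isomorphism between the boundary restrictions of the coarse groupoids of [STY], although we will not need groupoids.

**Theorem A (ZFC).** *Let $X$ and $Y$ be spaces.*

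1. *$Q_u^*(X)\cong Q_u^*(Y)$ if and only if $X$ and $Y$ are boundary isomorphic. Moreover, every isomorphism, after composition with an inner automorphism, carries $\ell^\infty(X)/c_0(X)$ onto $\ell^\infty(Y)/c_0(Y)$.*
2. *$Q_u^*(X)$ and $Q_u^*(Y)$ are Morita equivalent if and only if $X$ is boundary isomorphic to a space coarsely equivalent to $Y$.*
3. *If $Q^*(X)\cong Q^*(Y)$, then $Q_u^*(X)$ and $Q_u^*(Y)$ are Morita equivalent.*

Countable groups are given proper right-invariant metrics.

**Theorem B (ZFC).** *Let $G$ and $H$ be countably infinite groups.*

1. *$Q_u^*(G)\cong Q_u^*(H)$ if and only if $G$ and $H$ are bijectively coarsely equivalent.*
2. *The following are equivalent: $Q^*(G)\cong Q^*(H)$; the uniform Roe coronas are Morita equivalent; $G$ and $H$ are coarsely equivalent.*

For finitely generated groups, these two geometric relations are bi-Lipschitz equivalence and quasi-isometry.

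For general spaces, the only set theory needed is commutative. Let (Triv) be the statement that every self-homeomorphism of $\partial\mathbb N$ is induced by a bijection between cofinite sets. It is consistent with ZFC [Sh] and follows from $\mathrm{OCA_T}$ alone [DFV].

**Corollary C.** *Assume* (Triv). *Then $Q_u^*(X)\cong Q_u^*(Y)$ if and only if some cofinite subsets of $X$ and $Y$ are bijectively coarsely equivalent. Also, $Q^*(X)\cong Q^*(Y)$ if and only if $X$ and $Y$ are coarsely equivalent.*

This removes property A from [BFV, Corollary 1.10], weakens its axioms, and adds the non-uniform corona.

The method also applies outside coarse geometry. A Boolean algebra has the *separation property* if, whenever two sequences satisfy $p_nq_m=0$ for all $n,m$, some $r$ satisfies $p_n\le r$ and $q_nr=0$ for all $n$. Complete Boolean algebras have this property. A *crossed-product algebra* of an action $G\curvearrowright K$ is any C\*-algebra generated by a unital copy of $C(K)$ and a unitary representation of $G$ implementing the action.

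**Theorem D (ZFC).** *Let countable groups $G,H$ act freely on nonempty, compact, totally disconnected Hausdorff spaces $K,L$ whose clopen algebras have the separation property. Let $A,B$ be crossed-product algebras of these actions. If $A$ and $B$ are Morita equivalent, then $G$ and $H$ are coarsely equivalent. If $A\cong B$, then $G$ and $H$ are bijectively coarsely equivalent.*

For example, the Furstenberg boundary $\partial_FG$ is extremally disconnected, and the action on it is free when $G$ is C\*-simple [KK, BKKO]. So among finitely generated C\*-simple groups, $C(\partial_FG)\rtimes_rG$ determines $G$ up to bi-Lipschitz equivalence.

### Method

The key idea of [MV, Proposition 3.2] is that if all signed sums of a family of orthogonal projections are uniformly local, then averaging over the signs forces one projection to carry a definite amount of mass. We apply this to all finite partitions of a possibly atomless Boolean algebra, in the GNS representation of a single boundary point. The bound does not depend on the partition, so it produces an atom of a spectral measure (§4).

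The required uniformity comes from a Boolean argument (§3), so no isomorphism has to be lifted. In §5 we turn each atom into an exact local conjugacy. In §7 we show that the boundary dynamics determine the essential norm, even without property A.

### Standard facts

We use the following without further comment.

* For each $R$, the pairs at distance at most $R$ are covered by the graphs of finitely many partial translations. Hence every finite-propagation operator on $\ell^2(X)$ is a finite sum of terms $v_tf$. Here $f\in\ell^\infty(X)$, $v_t$ is the partial isometry of $t$, and $t$ lies in a fixed countable family.
* The domain of a partial injection $t$ splits into its fixed set $S_0$ and three sets $S_i$ with $tS_i\cap S_i=\emptyset$.
* Two partial injections that induce the same boundary map agree off a finite set.
* A coarse equivalence induces a spatial isomorphism of Roe algebras, and hence an isomorphism of Roe coronas.

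We write $[n]=\{1,\dots,n\}$ and give $Y\times[n]$ the sum metric. Thus $M_n(Q_u^*(Y))=Q_u^*(Y\times[n])$.

## 2. Diagonals

Let $A$ be a unital C\*-algebra. Let $D\subseteq A$ be an abelian C\*-subalgebra that contains $1$ and is generated by its projections. We identify these projections with clopen subsets of the spectrum $\widehat D$. Partitions are always finite, and a *symmetry* is a self-adjoint unitary.

We say that $D$ has the *extension property* if each $y\in\widehat D$ extends to a unique state $\psi_y$ of $A$. This state is then pure.

A *normalizer* is a partial isometry $s$ with $sDs^*\cup s^*Ds\subseteq D$. Normalizers are closed under products and adjoints. Each induces a homeomorphism from the clopen set $s^*s$ onto $ss^*$.

Call $D$ an *F-diagonal* if it has the extension property, its normalizers span a dense subspace of $A$, and its projections have the separation property. We do not require a faithful conditional expectation, since the canonical expectation of a corona need not be faithful. Call $D$ *co-separable* if $A$ is generated by $D$ and a countable set.

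**Example 2.1.** The algebra $D_X=\ell^\infty(X)/c_0(X)=C(\partial X)$ is a co-separable F-diagonal of $Q_u^*(X)$.

Indeed, a state extending $x\in\partial X$ has $D_X$ in its multiplicative domain. It therefore vanishes on $v_t1_{S_i}=1_{tS_i}v_t1_{S_i}$ for $i\ne0$, and takes the value $(1_{S_0}f)(x)$ on $v_tf$. So it is unique, and equals $T\mapsto\lim_{z\to x}\langle T\delta_z,\delta_z\rangle$. For separation, if all the sets $P_n\cap Q_m$ are finite, use $\bigcup_n(P_n\setminus\bigcup_{m\le n}Q_m)$.

Similarly, $C(K)\subseteq A$ in Theorem D is a co-separable F-diagonal: freeness forces $\psi_y(\sum_g u_gf_g)=f_1(y)$. If $D\subseteq A$ is a co-separable F-diagonal, then so is $D\otimes\mathbb C^n\subseteq M_n(A)$, and so is $Dq\subseteq qAq$ for a nonzero projection $q\in D$.

Our main technical result is the following uniqueness theorem. For uniform Roe algebras, whose diagonals are atomic, uniqueness theorems were proved in [WW] and [V].

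**Theorem 2.2.** *Let $D$ be a co-separable F-diagonal of $A$. Let $e\in A$ be a full projection, and let $C$ be an F-diagonal of $eAe$. Then there are $n$ and $v\in M_{n,1}(A)$ such that*
$$v^*v=e,\qquad q:=vv^*\in D\otimes\mathbb C^n,\qquad vCv^*=(D\otimes\mathbb C^n)q.$$

The proof occupies §§3–5. We first record some familiar consequences of the extension property.

**Lemma 2.3.** *Suppose $D\subseteq A$ has the extension property. Let $a\in A$ and $y\in\widehat D$, and let $s$ be a normalizer.*

(a) *For every $\varepsilon>0$ there is a projection $q\ni y$ with $\|qaq-\psi_y(a)q\|<\varepsilon$.*

(b) *$\operatorname{dist}(a,D)\le\sup_u\|[a,u]\|$, where $u$ runs over the symmetries of $D$.*

(c) *There is $q\ni y$ with $qsq\in D$. In particular, $|\psi_y(s)|\in\{0,1\}$.*

(d) *Let $\mathcal S$ be a set of normalizers such that $\mathcal SD$ spans a dense subspace. Then the partial homeomorphism of $s$ is pieced together from finitely many clopen restrictions of those of elements of $\mathcal S$.*

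*Proof.* (a) We may assume $a=a^*$. If the claim fails, then for each $q\ni y$ there is a state $\rho_q$ with $\rho_q(q)=1$ and $|\rho_q(a)-\psi_y(a)|\ge\varepsilon$. A cluster point is a second extension of $y$.

(b) By (a) and compactness, there are partitions $(q_i)$ of $1$ with $\sum q_iaq_i$ arbitrarily close to $D$. This sum is the average of $uau$ over $u=\sum\pm q_i$.

(c) Choose $q\ni y$ with $\|qsq-\psi_y(s)q\|<1$. For every projection $r\le q$ in $D$, the partial isometry $rs(q-r)$ has norm less than $1$, so it is zero. Thus $qsq$ commutes with $D$. By (b), it is a partial isometry in $D$.

(d) Let $y\in s^*s$. By density, $\psi_y(t^*s)\ne0$ for some $t\in\mathcal S$. By (c), $d=qt^*sq$ is a unitary of $Dq$ for some $q\ni y$. Then
$$(sq-td)^*(sq-td)\le q-2q+q=0,$$
so $sq=td$. Now use compactness of $s^*s$. ∎

## 3. Uniform approximation from the separation property

For $\ell^\infty$, uniform approximability is proved using strong convergence [BF]. That is unavailable in a corona. The following substitute is modelled on Koppelberg's argument about chains of subalgebras of Boolean algebras [K].

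A *filtration* of a C\*-algebra $B$ is a sequence of subsets $0\in B_1\subseteq B_2\subseteq\cdots$ with dense union, such that for each $n$ some $B_m$ contains $a\pm b$ and $ab$ for all $a,b\in B_n$. The sets $B_n$ need not be linear subspaces.

**Lemma 3.1.** *Let $(B_n)$ be a filtration of $B$. Let $C\subseteq B$ be an abelian C\*-subalgebra, with its own unit $e$, whose projections have the separation property. Then $\operatorname{dist}(r,B_n)\to0$ uniformly over the projections $r\in C$.*

*Proof.* All projections below belong to $C$. Put
$$\beta(p)=\lim_n\ \sup_{r\le p}\operatorname{dist}(r,B_n).$$
We must show that $\beta(e)=0$.

*Step 1: $\beta(p_1+p_2)=\max_i\beta(p_i)$ when $p_1p_2=0$.* Only "$\le$" needs proof. Let $\gamma>\max_i\beta(p_i)$. There is $n$ such that for each $r\le p_1+p_2$ we can find $a_i\in B_n$ with $\|a_i-rp_i\|<\gamma$. By orthogonality,
$$\|r-p_1a_1p_1-p_2a_2p_2\|<\gamma.$$
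Replace $p_1,p_2$ here by fixed approximants from $\bigcup_kB_k$. Since $\|a_i\|\le1+\gamma$, the additional error can be made arbitrarily small, uniformly in $r$. The resulting approximants of $r$ all lie in one $B_m$. Hence $\beta(p_1+p_2)\le\gamma$.

*Step 2: $\beta(p_k)\to0$ for every orthogonal sequence $(p_k)$.* Otherwise, after passing to a subsequence, $\beta(p_k)>\varepsilon$ for all $k$, where $0<\varepsilon<1$. Choose $n_k\ge k$ and $a_k\in B_{n_k}$ with $\|a_k-p_k\|<\varepsilon/3$. Choose $m_k$ with $B_{n_k}B_{n_k}\subseteq B_{m_k}$. Then choose $r_k\le p_k$ with $\operatorname{dist}(r_k,B_{m_k})>\varepsilon$.

Separating $(r_k)$ from $(p_k-r_k)$ gives $r$ with $rp_k=r_k$ for all $k$. Choose $n$ and $a\in B_n$ with $\|a-r\|<\varepsilon/3$. For $k\ge n$ we have $aa_k\in B_{m_k}$ and $\|aa_k-r_k\|<\varepsilon$, a contradiction.

*Step 3: $\operatorname{dist}(p_k,B_k)\to0$ for every orthogonal sequence $(p_k)$.* Otherwise there are $\varepsilon>0$ and disjoint infinite sets $I_1,I_2,\dots$ of indices at which the distance exceeds $\varepsilon$. Choose $r_j'$ that dominates $p_k$ for $k\in I_j$ and is orthogonal to every other $p_k$. The projections $r_j=r_j'\prod_{i<j}(e-r_i')$ are orthogonal, and $r_j\ge p_k$ for $k\in I_j$. So $\beta(r_j)\ge\varepsilon$ for all $j$, contrary to Step 2.

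*Step 4.* Suppose $\beta(e)=4\gamma>0$, and put $e_1=e$. Given $e_k$ with $\beta(e_k)=4\gamma$, choose $n\ge k$ with $\operatorname{dist}(e_k,B_n)<\gamma$. Choose $m\ge n$ with $B_n-B_n\subseteq B_m$, and $r\le e_k$ with $\operatorname{dist}(r,B_m)>3\gamma$. Then both $r$ and $e_k-r$ have distance more than $2\gamma$ from $B_k$.

By Step 1, one of these two projections has $\beta$-value $4\gamma$. Call it $e_{k+1}$, and call the other $p_k$. The orthogonal sequence $(p_k)$ contradicts Step 3. ∎

## 4. Random signs produce atoms

We use the random-sign principle of [MV] in a fourth-moment form. This moment computation was used by Zhang [Z, §4] for atomic diagonals.

**Lemma 4.1.** *Let $(\xi_z)$ be an orthonormal basis of a Hilbert space. Let $q_1,\dots,q_k$ be pairwise orthogonal projections, and let $\xi$ be a unit vector with $\sum q_i\xi=\xi$. Suppose that for every choice of signs, $\zeta_\epsilon=\sum\epsilon_iq_i\xi$ is within $1/2$ of a vector with at most $N$ nonzero coordinates. Then*
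$$\max_i\|q_i\xi\|^2\ge\frac1{6N}.$$

*Proof.* Each $\zeta_\epsilon$ is a unit vector, and at most $N$ of its coordinates carry at least $3/4$ of its squared norm. By Cauchy–Schwarz, $\sum_z|\langle\zeta_\epsilon,\xi_z\rangle|^4\ge1/(2N)$.

Put $m_z=\sum_i|\langle q_i\xi,\xi_z\rangle|^2$. Then $\sum_zm_z=1$ and
$$m_z\le\sum_i\|q_i\xi\|^2\|q_i\xi_z\|^2\le\max_i\|q_i\xi\|^2.$$
Independent uniform signs satisfy $\mathbb E|\sum\epsilon_i\alpha_i|^4\le3(\sum|\alpha_i|^2)^2$ for complex $\alpha_i$. Averaging therefore gives
$$\frac1{2N}\le3\sum_zm_z^2\le3\max_i\|q_i\xi\|^2.\qquad∎$$

In the rest of §4 and in §5, assume the hypotheses of Theorem 2.2. Each $x\in\widehat C$ extends to a unique state $\varphi_x$ of $A$, because any extension is supported on $e$. This state is pure. We keep the notation $\psi_y$ for $y\in\widehat D$.

**Proposition 4.2.** *For every $x\in\widehat C$ there are $y\in\widehat D$ and a unitary $u\in A$ such that $\varphi_x(a)=\psi_y(uau^*)$ for all $a\in A$.*

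*Proof.* Let $(\pi,\mathcal H,\xi)$ be the GNS representation of $\varphi_x$, and put $\mathcal H_0=\pi(e)\mathcal H$. The vectors $\pi(s)\xi$, with $s$ a normalizer of $C$ in $eAe$, span a dense subspace of $\mathcal H_0$. By Lemma 2.3(c), their inner products have modulus $0$ or $1$. So $\mathcal H_0$ has an orthonormal basis such that each $\pi(s)\xi$ is a multiple of a basis vector.

Since $e$ is full, there are $a_1=e$ and $a_2,\dots,a_m\in(1-e)Ae$ with $\sum a_ia_i^*=1$. Define an embedding and an isometry by
$$\iota:A\to M_m(eAe),\quad \iota(a)=(a_i^*aa_j)_{ij},\qquad V:\mathcal H\to\mathcal H_0^m,\quad V\zeta=(\pi(a_i^*)\zeta)_i.$$
Let $M_m(eAe)$ act on $\mathcal H_0^m$ through $\pi$. Then $\iota(a)V=V\pi(a)$ and $V\xi=(\xi,0,\dots,0)$.

Let $B_n$ be the set of matrices each of whose entries is a linear combination of at most $n$ normalizers of $C$. This is a filtration of $M_m(eAe)$. An element of $B_n$ sends $V\xi$ to a vector with at most $mn$ nonzero coordinates.

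Apply Lemma 3.1 to $\iota(D)$. Since a symmetry is a difference of two projections, there is $n$ such that $\operatorname{dist}(\iota(w),B_n)<1/2$ for every symmetry $w\in D$. By Lemma 4.1, every partition of $1$ in $D$ has a member $q$ with
$$\varphi_x(q)=\|\iota(q)V\xi\|^2\ge\frac1{6mn}.$$

By compactness, there is $y\in\widehat D$ such that $\varphi_x(q)\ge1/(6mn)$ for all $q\ni y$. The decreasing net $(\pi(q))_{q\ni y}$ therefore has a nonzero strong limit. A unit vector $\zeta$ in the range of this limit defines a state extending $y$, which must be $\psi_y$. As $\pi$ is irreducible, Kadison's transitivity theorem gives a unitary $u\in A$ with $\pi(u)\xi=\zeta$. ∎

## 5. From an atom to a local conjugacy

Call a projection $q\in D$ *$\eta$-small* if $\operatorname{dist}(qrq,D)<\eta$ for every projection $r\in C$. This property passes to subprojections in $D$.

**Lemma 5.1.** *For every $\eta>0$, there is a partition of $1$ into $\eta$-small projections.*

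*Proof.* By co-separability, $A$ is generated by $D$ and a countable set $\{s_1,s_2,\dots\}$ of normalizers. We may assume that this set contains $1$ and is closed under products and adjoints. Since $ds=s(s^*ds)$ for $d\in D$, the sets $B_n=\sum_{i\le n}s_iD$ form a filtration.

By Lemma 3.1, there is $n$ such that every projection of $C$ has distance less than $\eta$ from $B_n$. By Lemma 2.3(c) and compactness, there is a partition of $1$ whose members satisfy $qB_nq\subseteq D$. ∎

**Proposition 5.2.** *For each $x\in\widehat C$ there is a partial isometry $v\in A$ such that $p=v^*v$ lies in $C$ and contains $x$, $q=vv^*$ lies in $D$, and $vCv^*=Dq$.*

*Proof.* Conjugating $e$ and $C$ by the unitary of Proposition 4.2, we may assume $\varphi_x=\psi_y$.

We use two elementary facts. Commuting projections at distance less than $1$ are equal. A projection at distance less than $\gamma\le1/2$ from a C\*-subalgebra is at distance less than $2\gamma$ from a projection in it.

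*Step 1: an isomorphism close to the identity.* Put $\delta=1/20$ and $\varepsilon=\delta/6$. Choose an $\varepsilon$-small $q_0\ni y$. Since $\varphi_x(1-q_0)=0$, Lemma 2.3(a) gives a projection $p\ni x$ in $C$ with $\|(1-q_0)p\|<\varepsilon$.

For each projection $r\in Cp$ we have $\|r-q_0rq_0\|<2\varepsilon$, so $\operatorname{dist}(r,D)<3\varepsilon$. Hence there is a unique projection $\theta(r)\in D$ with
$$\|r-\theta(r)\|<\delta.$$
Put $q=\theta(p)$. Then $\theta(rr')=\theta(r)\theta(r')$ and $\theta(p-r)=q-\theta(r)$, because in each case the two sides are commuting projections within $3\delta$ of each other. Also, $\theta(r)=0$ forces $r=0$. So $\theta$ extends to an injective \*-homomorphism $Cp\to Dq$. It satisfies $\|u-\theta(u)\|<2\delta$ for every symmetry $u$ of $Cp$.

To see that $\theta$ is onto, let $d\in Dq$ be a projection. For a symmetry $u$ of $C$,
$$\|[pdp,u]\|\le\|[d,\,up-\theta(up)]\|\le4\delta.$$
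Lemma 2.3(b) gives $\operatorname{dist}(pdp,Cp)\le4\delta$. Since $\|d-pdp\|<2\delta$, some projection $r\in Cp$ satisfies $\|d-r\|<12\delta$. Then $\|d-\theta(r)\|<13\delta<1$, so $d=\theta(r)$.

*Step 2: implementing $\theta$ inside $A$.* For a partition $\mathcal R$ of $p$ in $C$, put
$$w_{\mathcal R}=\sum_{r\in\mathcal R}\theta(r)r.$$
This is the average of $\theta(u)u$ over $u=\sum_{r\in\mathcal R}\pm r$, so $\|w_{\mathcal R}-p\|\le2\delta$. Such averages are standard in perturbation theory; compare [C]. We claim that here they converge *in norm* under refinement.

Fix $\eta>0$. By Lemma 5.1 and surjectivity of $\theta$, we can choose $\mathcal R$ so that $\theta(r)$ is $\eta$-small for each $r\in\mathcal R$. Suppose such an $r$ is the sum of two projections $a,b\in C$. Smallness gives $\|\theta(a)b\theta(b)\|<\eta$. From
$$\theta(a)b=\theta(a)b\theta(b)+\theta(a)b\,(b-\theta(b))$$
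we get $\|\theta(a)b\|\le\eta+\delta\|\theta(a)b\|$. Thus $\|\theta(a)b\|\le2\eta$.

Let $\mathcal R'$ refine $\mathcal R$, and let $u$ be a signed sum of the members of $\mathcal R'$. For $r\in\mathcal R$, write $ur=r_+-r_-$ with $r=r_++r_-$. Then
$$w_{\mathcal R}-\theta(u)w_{\mathcal R}u=2\sum_{r\in\mathcal R}\big(\theta(r_+)r_-+\theta(r_-)r_+\big).$$
The terms $\theta(r_\pm)r_\mp$ have pairwise orthogonal left supports and pairwise orthogonal right supports. So the right-hand side has norm at most $4\eta$. Averaging over $u$ gives $\|w_{\mathcal R}-w_{\mathcal R'}\|\le4\eta$, which proves the claim.

The limit $w\in qAp$ satisfies $wr=\theta(r)w$ for every projection $r\in Cp$. In particular, $w^*w$ commutes with $Cp$. Since $\|w-p\|\le2\delta$ and $\|w-q\|\le3\delta$, the elements $w^*w$ and $ww^*$ are invertible in $pAp$ and $qAq$ respectively. Hence $v=w(w^*w)^{-1/2}$ is a partial isometry from $p$ to $q$ that implements $\theta$. ∎

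*Proof of Theorem 2.2.* Cover $\widehat C$ by finitely many of the projections given by Proposition 5.2, and shrink them to a partition $e=p_1+\dots+p_n$. Restrict the corresponding partial isometries to these projections. The column $v$ with these entries has the required properties. ∎

## 6. From algebras to geometry

We need a matching lemma. Hall's theorem is used in a similar way in [WW, V, Z].

**Lemma 6.1.** *Let $T:\ell^2(I)\to\ell^2(J)$ be bounded, with finitely many nonzero entries in each row and column. If $T$ is Fredholm, there is a bijection $b$ between cofinite subsets of $I$ and $J$ with $T_{b(i),i}\ne0$. If $T$ is invertible, one can take $b$ to be a bijection $I\to J$.*

*Proof.* Choose cofinite sets $I_0,J_0$ such that $T$ is injective on $\ell^2(I_0)$ and $T^*$ is injective on $\ell^2(J_0)$. In the invertible case take $I_0=I$ and $J_0=J$.

Consider the locally finite bipartite graph of nonzero entries. Counting dimensions verifies Hall's condition on $I_0$ and on $J_0$. So there are a matching $M_1$ covering $I_0$ and a matching $M_2$ covering $J_0$.

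On each component of $M_1\cup M_2$, one of the two matchings covers all the vertices from $I_0\cup J_0$. Otherwise the component would be an alternating path from $I_0$ to $J_0$ that starts in $M_1$ and ends in $M_2$. Its length would be even, which is impossible. Choose a suitable matching on each component. ∎

### Proof of Theorem A(1) and A(2): the forward implications

By Lemma 2.3(d), $\Gamma_X$ is exactly the set of partial homeomorphisms induced by normalizers of $D_X$. Here we use that finitely many partial translations with almost disjoint domains and almost disjoint ranges can be glued after deleting finitely many points. Consequently, an isomorphism of uniform Roe coronas that preserves the diagonals induces a boundary isomorphism.

Suppose the coronas are Morita equivalent. Since they are unital, $Q_u^*(X)$ is isomorphic to a full corner of some $M_k(Q_u^*(Y))$. Theorem 2.2 gives a set $Z\subseteq Y\times[N]$, with $1_Z$ full, and a diagonal-preserving isomorphism
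$$Q_u^*(X)\cong1_Z\,Q_u^*(Y\times[N])\,1_Z=Q_u^*(Z).$$
The set $Z$ is coarsely dense. Otherwise choose points $z_j$ with $d(z_j,Z)\to\infty$. A cluster point of their vector states is a state of the corona that vanishes on the ideal generated by $1_Z$, contradicting fullness. So $Z$ is coarsely equivalent to $Y$ and boundary isomorphic to $X$.

Now let $\Phi:Q_u^*(X)\to Q_u^*(Y)$ be an isomorphism. Apply Theorem 2.2 with $e=1$ and $C=\Phi(D_X)$. We obtain $Z\subseteq Y\times[n]$ and $v$ with
$$v^*v=1,\qquad vv^*=1_Z,\qquad v\Phi(D_X)v^*=D_Z.$$
Lift $v$ to a norm limit of finite-propagation operators $\ell^2(Y)\to\ell^2(Z)$. The lift is Fredholm, so some finite-propagation operator $\ell^2(Y)\to\ell^2(Z)$ is Fredholm.

Lemma 6.1 gives a bijection of bounded displacement between cofinite subsets of $Y$ and $Z$. It defines $w\in M_{n,1}(Q_u^*(Y))$ with $w^*w=1$, $ww^*=1_Z$ and $wD_Yw^*=D_Z$. The unitary $w^*v$ conjugates $\Phi(D_X)$ onto $D_Y$. ∎

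### Proof of Theorem D

Suppose $A$ and $B$ are Morita equivalent. As above, Theorem 2.2 gives a clopen set $q\subseteq L\times[N]$, full as a projection, and a diagonal-preserving isomorphism $A\cong qM_N(B)q$. Let $h:K\to q$ be the induced homeomorphism. Fix $x\in K$, let $y\in L$ be the first coordinate of $h(x)$, and put
$$Z=\{(k,i)\in H\times[N]:(ky,i)\in q\}.$$

By Lemma 2.3(d), for each $s\in G$ the map $hsh^{-1}$ is pieced together from finitely many maps $(l,i)\mapsto(kl,j)$. Conversely, each such map, viewed as a partial homeomorphism of $q$, is pieced together from finitely many maps $hsh^{-1}$.

It follows that $h(Gx)=\{(ky,i):(k,i)\in Z\}$. By freeness, $h$ defines a bijection $b=(b_1,b_2):G\to Z$. The first finiteness statement says that for each $s$, the element $b_1(sg)b_1(g)^{-1}$ takes finitely many values as $g$ varies. So $b$ is controlled. The second shows in the same way that $b^{-1}$ is controlled.

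Let $U\subseteq L$ be the image of $q$ under the first coordinate map. Every orbit meets $U$: if the orbit of $l$ did not, then $\psi_{(l,1)}$ would vanish on the ideal generated by $q$. By compactness, finitely many translates of $U$ cover $L$. Hence $Z$ is coarsely dense in $H\times[N]$, and $G$ is coarsely equivalent to $H$.

If $A\cong B$, we apply Theorem 2.2 with $e=1$. Then $q=vv^*$ for some $v\in M_{N,1}(B)$ with $v^*v=1$. In the GNS representation of $\psi_y$, the algebra $B$ acts on $\ell^2(H)$. The group acts by left translations, and $f\in C(L)$ acts by multiplication by $k\mapsto f(ky)$.

Thus $v$ gives a unitary $\ell^2(H)\to\ell^2(Z)$ that is a norm limit of finite-propagation operators. Some of these operators are invertible. Lemma 6.1 gives a bijection $H\to Z$ of bounded displacement. Composing its inverse with $b$ gives a bijective coarse equivalence $G\to H$. ∎

## 7. The boundary determines the norm

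We now prove the reverse implication in Theorem A(1). Without property A, the corona is not the reduced C\*-algebra of the boundary groupoid, so its norm cannot be computed from the orbits. Instead, we express positivity of a quadratic form by a pointwise inequality between bounded functions. Such an inequality can be transported by a boundary isomorphism.

**Lemma 7.1.** *Let $T$ be a self-adjoint finite-propagation operator on $\ell^2(X)$ whose essential spectrum contains a positive number. There is $\eta>0$ such that, outside any given finite set, there is a finitely supported $\xi$ with $\|\xi\|_\infty=1$ and*
$$\operatorname{Re}\big(\overline{\xi(x)}\,(T\xi)(x)\big)\ge\eta|\xi(x)|\qquad(x\in X).$$

*Proof.* There is $c>0$ such that, outside any finite set, there is a finitely supported unit vector $\zeta$ with $\langle T\zeta,\zeta\rangle>2c$. Put
$$M=\sup_x\sum_y|T_{xy}|,\qquad L=M/c,\qquad \eta=\tfrac c2\exp(-L).$$

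For $t\in\mathbb R$, let $\zeta_t$ be the restriction of $\zeta$ to $\{x:t\le\log|\zeta(x)|<t+L\}$. Two points $x,y$ in the support of $\zeta$ both belong to this set for a set of parameters $t$ of measure $\big(L-\big|\log|\zeta(x)/\zeta(y)|\big|\big)_+$. For $\alpha,\beta>0$ we have $\alpha\beta|\log(\alpha/\beta)|\le(\alpha^2+\beta^2)/2$. Therefore
$$\left|\frac1L\int\langle T\zeta_t,\zeta_t\rangle\,dt-\langle T\zeta,\zeta\rangle\right|\le\frac1L\sum_{x,y}|T_{xy}|\frac{|\zeta(x)|^2+|\zeta(y)|^2}{2}\le c.$$
Also $L^{-1}\int\|\zeta_t\|_2^2\,dt=1$. So $\langle T\zeta_t,\zeta_t\rangle>c\|\zeta_t\|_2^2$ for some $t$.

The nonzero entries of $\xi_0=\exp(-t-L)\zeta_t$ have modulus between $\exp(-L)$ and $1$. Hence the function
$$J(\xi)=\langle T\xi,\xi\rangle-2\eta\|\xi\|_1$$
is positive at $\xi_0$. Let $\xi$ maximize $J$ among the vectors supported in $\operatorname{supp}\xi_0$ with $\|\xi\|_\infty\le1$.

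Since $J(\lambda\xi)\ge\lambda^2J(\xi)$ for $\lambda\ge1$, we have $\|\xi\|_\infty=1$. Multiplying the single coordinate $\xi(x)$ by $\lambda\in[0,1]$ cannot increase $J$. So the derivative at $\lambda=1$ is nonnegative, and this is the required inequality. ∎

**Proposition 7.2.** *A boundary isomorphism $h:\partial X\to\partial Y$ induces an isomorphism $Q_u^*(X)\cong Q_u^*(Y)$.*

*Proof.* Let $\mathcal A_X\subseteq Q_u^*(X)$ be the image of the finite-propagation operators. Such an operator $T$ also acts on $\ell^\infty(X)/c_0(X)=C(\partial X)$. It acts as zero exactly when its entries tend to zero, that is, exactly when it is compact. Indeed, if the entries do not tend to zero, apply $T$ to the indicator of an infinite, widely separated set of columns containing large entries.

So $\mathcal A_X$ is faithfully represented on $C(\partial X)$. Its image is spanned by the maps $g\mapsto(fg)\circ\gamma^{-1}$, extended by zero, where $f\in C(\partial X)$ and $\gamma\in\Gamma_X$. Conjugation by $h$ therefore gives a \*-isomorphism
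$$\Theta:\mathcal A_X\to\mathcal A_Y,\qquad \Theta(v_\gamma f)=v_{h\gamma h^{-1}}\,(f\circ h^{-1}).$$
It remains to show that $\Theta$ is isometric. We prove the following statement.

$(*)$ *If $a=a^*\in\mathcal A_X$ has a positive spectral value in $Q_u^*(X)$, then $\Theta(a)$ has a nonnegative spectral value in $Q_u^*(Y)$.*

Applied to $a=b^*b-\lambda$, this rules out $\|\Theta(b)\|^2<\lambda<\|b\|^2$. By symmetry, $\Theta$ is then isometric.

Let $T,T'$ be self-adjoint finite-propagation lifts of $a,\Theta(a)$. By Lemma 7.1, choose vectors $\xi_k$ whose supports $S_k$ satisfy $d(S_k,S_l)>k+\operatorname{prop}(T)$ for $l<k$. Put $S=\bigcup_kS_k$. Write the bounded function $\sum_k\xi_k$ as $\sigma\rho$, where $\rho$ is its modulus and $|\sigma|=1_S$. Then $\rho\notin c_0(X)$ and
$$\operatorname{Re}\big(\bar\sigma\cdot T(\sigma\rho)\big)\ge\eta1_S.$$

Transport this inequality by $h$, and lift the functions to $Y$. We obtain $S'\subseteq Y$ with $\partial S'=h(\partial S)$, and bounded functions $\sigma',\rho'$ supported in $S'$. They satisfy $\rho'\ge0$, $\rho'\notin c_0(Y)$, and
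$$\operatorname{Re}\big(\overline{\sigma'}\cdot T'(\sigma'\rho')\big)(y)\ge\eta/2\tag{1}$$
for all but finitely many $y\in S'$.

Join two points of $S'$ when their distance is at most $\operatorname{prop}(T')$. We claim that every component of this graph is finite.

Suppose $W$ is an infinite component. Write $h^{-1}(\partial W)=\partial V$ with $V\subseteq S$. For $I\subseteq\mathbb N$, put $V_I=V\cap\bigcup_{k\in I}S_k$, and write $h(\partial V_I)=\partial W_I$ with $W_I\subseteq W$. Since $V$ meets infinitely many $S_k$, there are uncountably many distinct sets $\partial V_I$. Hence there are uncountably many distinct sets $W_I$.

No element of $\Gamma_X$ sends a point of $\partial V_I$ into $\partial V\setminus\partial V_I$. So no element of $\Gamma_Y$ sends a point of $\partial W_I$ into $\partial W\setminus\partial W_I$. It follows that only finitely many edges join $W_I$ to $W\setminus W_I$, since otherwise infinitely many disjoint such edges would define a partial translation doing so.

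In a connected graph, a set of vertices is determined up to complement by its edge boundary. As $W$ is countable, only countably many of its subsets have finite edge boundary. This contradiction proves the claim.

There are therefore infinitely many finite components $W$ on which (1) holds everywhere and $\rho'$ is not identically zero. For these components, the vectors $\xi_W=1_W\sigma'\rho'$ satisfy
$$\langle T'\xi_W,\xi_W\rangle=\sum_{y\in W}\rho'(y)\operatorname{Re}\big(\overline{\sigma'}\cdot T'(\sigma'\rho')\big)(y)>0.$$
After normalization they form an orthonormal sequence. So the essential spectrum of $T'$ meets $[0,\infty)$, which proves $(*)$. ∎

This completes the proof of Theorem A(1).

## 8. Roe coronas

Fix a unit vector $\omega\in\ell^2$. Let $E\in C^*(X)$ be the projection onto $\ell^2(X)\otimes\omega$, and let $e_X$ be its image in $Q^*(X)$. Then $e_XQ^*(X)e_X=Q_u^*(X)$. The projection $e_X$ is not full, but the closed ideal $J_X$ that it generates has an intrinsic description.

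**Proposition 8.1.** *Among the essential closed ideals of $Q^*(X)$ that are generated by one element, $J_X$ is the smallest.*

*Proof.* We first show that $J_X$ is essential. Let $a\in C^*(X)$ be noncompact. Since $a1_F$ is compact for every finite $F$, there are unit vectors $\xi_k$ with disjoint finite supports in $X$ and $\inf_k\|a\xi_k\|>0$.

Let $b$ send $\delta_z\otimes\omega$ to $\delta_z\otimes\xi_k(z)/\|\xi_k(z)\|$ for $z\in\operatorname{supp}\xi_k$, and vanish on the orthogonal complement of these vectors. Then $b=bE\in C^*(X)$ and $bb^*\xi_k=\xi_k$. So $abb^*$ is noncompact, and the class of $a$ does not annihilate $J_X$.

Now let $I$ be the closed ideal generated by the class of some $a\in C^*(X)$, and suppose $e_X\notin I$. We show that $I$ is not essential.

The ideal $e_XIe_X$ of $Q_u^*(X)$ is proper. Take a character of the image of $D_X$ in the quotient, and extend it to a state. By the extension property, its pullback is $\psi_x$ for some $x\in\partial X$. Thus $\psi_x$ vanishes on $e_XIe_X$.

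Fix $R$. For each $z\in X$, choose a unit vector $\zeta_z$ supported in the ball $B(z,R)$ with $\|a\zeta_z\|\ge\frac12\|a1_{B(z,R)}\|$. Define $b=bE$ by $b(\delta_z\otimes\omega)=\zeta_z$. By uniform local finiteness, $b$ is bounded and locally compact, and it has finite propagation. Hence
$$\lim_{z\to x}\|a\zeta_z\|^2=\psi_x(b^*a^*ab)=0.$$

Since $R$ was arbitrary, there are distinct points $z_k$ with $\|a1_{B(z_k,k)}\|<2^{-k}$. Put $S=\{z_k:k\in\mathbb N\}$. For every finite-propagation $c\in C^*(X)$, the sum $ac1_S=\sum_kac1_{\{z_k\}}$ is a norm-convergent sum of compact operators. By density, $ac1_S$ is compact for all $c\in C^*(X)$. So $I$ annihilates the nonzero class of $1_SE$. ∎

*End of the proof of Theorem A.* By Proposition 8.1, an isomorphism $Q^*(X)\to Q^*(Y)$ carries $J_X$ onto $J_Y$. The uniform Roe coronas are full corners of these ideals, so they are Morita equivalent. This proves (3).

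For the reverse implication in (2), suppose $X$ is boundary isomorphic to $Z$, and $Z$ is coarsely equivalent to $Y$. Then $Q_u^*(X)\cong Q_u^*(Z)$ by (1), and $Q^*(Z)\cong Q^*(Y)$. Now apply (3). ∎

## 9. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* By the three-set splitting recalled in §1, the left translation action of $G$ on $\partial G$ is free. By Example 2.1, the clopen algebra of $\partial G$ has the separation property. The algebra $Q_u^*(G)$ is a crossed-product algebra of this action.

Theorem D therefore shows that an isomorphism of uniform Roe coronas gives a bijective coarse equivalence of the groups, and that a Morita equivalence gives a coarse equivalence.

Conversely, a bijective coarse equivalence induces an isomorphism of uniform Roe coronas. A coarse equivalence induces an isomorphism of Roe coronas, which in turn gives a Morita equivalence of the uniform ones by Theorem A(3). ∎

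*Proof of Corollary C.* Under (Triv), a boundary isomorphism is induced by a bijection $b:X_0\to Y_0$ between cofinite subsets. Let $t$ be a partial translation of $X_0$. Then $btb^{-1}$ agrees off a finite set with a partial translation of $Y$, so it is itself a partial translation.

Finitely many partial translations cover the pairs at any given bounded distance, so $b$ is controlled. The same holds for $b^{-1}$. Conversely, every bijective coarse equivalence between cofinite subsets induces a boundary isomorphism.

The first assertion now follows from Theorem A(1). The second follows from Theorem A(2) and A(3), because a cofinite subset of a space is coarsely equivalent to that space. ∎
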